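\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Sal}{\mathrm{Sal}}
\renewcommand{\bar}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

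\title[Twisted second moments in half-integral weight]{Half-integral weight $L$-functions and twisted second moments with composite moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate the second moment of $L(\frac12,f,\chi)$ over the primitive characters $\chi$ modulo $q$, where $f$ is a holomorphic cusp form of half-integral weight. The error term saves a power of $q$ for every $q$ coprime to the level. Such a formula was known only for prime moduli, by work of Dunn and Zaharescu, with a saving of $q^{-1/600}$. We save $q^{-1/522}$ in general, and $q^{-1/36}$ when $q$ has no prime factor below $q^{1/6}$. It follows that the central values of a single large conductor determine the form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brief background}
Let $\kappa\ge\frac52$ be half an odd integer and let $4\mid D$. Write $S_\kappa(D,\psi)$ for the space of holomorphic cusp forms of weight $\kappa$, level $D$ and character $\psi$, in the sense of Shimura \cite{Sh}. To a form in this space and a Dirichlet character $\chi$ one attaches the entire function
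\[
L(s,f,\chi):=\sum_{n\ge1}\frac{a_f(n)\chi(n)}{n^s},\qquad\text{where}\qquad f(z)=\sum_{n\ge1}a_f(n)\,n^{\frac{\kappa-1}2}e(nz).
\]
It has a functional equation but no Euler product. For Hecke eigenforms, Hoffstein conjectured that it satisfies the Lindel\"of hypothesis all the same (see \cite[\S1]{DZ}), and K{\i}ral \cite{Ki} proved a subconvex bound. The sharp form of this conjecture on average is an asymptotic formula for
\begin{equation}\label{eq:moment}
\mM(f,g;q):=\sideset{}{^*}\sum_{\chi\bmod q}L(\tfrac12,f,\chi)\,\bar{L(\tfrac12,g,\chi)},
\end{equation}
where the sum runs over the $\phi^*(q)$ primitive characters modulo $q$.

In integral weight, a power saving for this moment was obtained by Blomer--Mili\'cevi\'c \cite{BM} for factorable moduli and by Kowalski--Michel--Sawin \cite{KMS} for primes. The remaining moduli were treated recently; see \cite{MQW,BP} and the references there.

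In half-integral weight, Dunn--Zaharescu \cite{DZ} evaluated $\mM(f,f;p)$ with an error of $O(p^{1-1/600+o(1)})$, for Kohnen newforms of level $4$ and primes $p\equiv1\pmod4$. Their estimate for Sali\'e sums was later sharpened in \cite{DKSZ,KSSZ}, and the moment was studied on average over the modulus in \cite{SSZ}. We know of no such formula for individual composite moduli. One obstacle is the condition of primitivity. In integral weight it is removed with the Hecke relations, which the coefficients $a_f(n)$ do not satisfy. The Ramanujan conjecture is also open for these coefficients.

\subsection{Main results}
We obtain a power saving for all moduli coprime to the level. To describe the main term, let $\tilde f(z):=(-i\sqrt D z)^{-\kappa}f(-1/(Dz))$ be the Fricke transform, and put
\[
C(f,g):=\frac{(4\pi)^\kappa}{\Gamma(\kappa)}\langle f,g\rangle,
\]
where the Petersson product is taken with respect to the invariant probability measure. For odd $q$, define
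\[
\lambda^0_q(n):=\one_{(n,q)=1},\qquad \lambda^1_q(n):=\prod_{p^2\mid q}\one_{p\nmid n}\prod_{p\|q}\frac{p-2+p^{-1}-\one_{p\nmid n}}{p-2},
\]
\[
\mZ_q(s):=\sum_{n\ge1}\frac{\lambda^0_q(n)\,a_f(n)\bar{a_g(n)}+\lambda^1_q(n)\,a_{\tilde f}(n)\bar{a_{\tilde g}(n)}}{n^s}.
\]
This Rankin--Selberg series has at most a simple pole at $s=1$. Let $z_q(f,g)$ be the constant term of its Laurent expansion there.

\begin{theorem}\label{thm:main}
Let $f,g\in S_\kappa(D,\psi)$, and let $q\ge3$ be coprime to $D$. Then
\[
\mM(f,g;q)=\phi^*(q)\left(2C(f,g)\frac{\phi(q)}q\Big(\log\frac{q\sqrt D}{2\pi}+\frac{\Gamma'}{\Gamma}\Big(\frac\kappa2\Big)\Big)+z_q(f,g)\right)+O_{f,g}\big(q^{1-\delta+o(1)}\big)
\]
with $\delta=\frac1{522}$, and $z_q(f,g)\ll_{f,g}(\log q)^{19/20}$. If every prime factor of $q$ is at least $q^{1/6}$, one can take $\delta=\frac1{36}$.
\end{theorem}

\begin{example}\label{ex:prime}
The exponent $\frac1{36}$ applies to primes, to their squares, and to products of two primes of similar size. For a prime $p$ one has $z_p=z_1+O(p^{-1/20})$, so
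\[
\mM(f,g;p)=(p-2)\big(2C(f,g)\log p+C'(f,g)\big)+O_{f,g}\big(p^{1-\frac1{36}+o(1)}\big)
\]
for a constant $C'(f,g)$. This improves the exponent $\frac1{600}$ of \cite[Theorem 1.1]{DZ}.
\end{example}

\begin{remark}
The forms need not be Hecke eigenforms or lie in the plus space, and they may be orthogonal. We do not treat Eisenstein series, or moduli that share a factor with $D$. The exponent $\frac1{522}$ has not been optimized.
\end{remark}

\subsection{An application}
Luo--Ramakrishnan \cite{LR} showed that a newform of integral weight is determined by its twisted central values. Theorem \ref{thm:main} gives a statement of this kind in half-integral weight, for any one large conductor.

\begin{corollary}\label{cor:det}
Let $q$ be coprime to $D$ and sufficiently large in terms of $\kappa$ and $D$. If $f,g\in S_\kappa(D,\psi)$ satisfy $L(\frac12,f,\chi)=L(\frac12,g,\chi)$ for all primitive $\chi$ modulo $q$, then $f=g$.
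\end{corollary}

\section{Outline}

\subsection{Structure of the paper}
The proof of Theorem \ref{thm:main} has three parts, which are assembled in Section \ref{sec:moment}.
\begin{itemize}
\item[I] (\emph{Sieving}). Section \ref{sec:sieve} writes the moment in terms of inner products on $(\Z/q\Z)^\times$ and removes the condition of primitivity.
\item[II] (\emph{Poincar\'e series}). Section \ref{sec:shifted} bounds the resulting shifted convolution sums, uniformly in the level.
\item[III] (\emph{Sali\'e sums}). Section \ref{sec:salie} handles the very unbalanced ranges, through bilinear forms to an arbitrary odd modulus.
\end{itemize}
The rest of this section is informal, and is not used in the proofs.

\subsection{First steps: Sieving}
The function $\Phi_f(z)=(\Im z)^{\kappa/2}f(z)$ is bounded, and $\Phi_f(\frac xq+\frac iM)$ is a sum of about $M$ Fourier coefficients. The moment is an integral, over $MN\ll q^2$, of the correlation between $\Phi_f(\frac xq+\frac iM)$ and $\Phi_g(\frac xq+\frac iN)$ after projecting to primitive characters in $x$.

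M\"obius inversion gives a term for each square-free $\ell\mid q$, which involves forms of level $D\ell^2$. We show that this term is $\ll\ell^{-1/6}$, for all $M$ and $N$, using the theta multiplier twice. It forces the multiples of $\ell$ to carry a proportion exactly $1/\ell$ of the mean square of $a_f$. It also makes the functional equation exchange the trivial and quadratic characters at a prime $p\,\|\,q$. This replaces the use of subconvexity in \cite{DZ}.

\subsection{The key step: Halving the loss from Hecke eigenvalues}
Let $M\le N$, $Z=N/(qM)$ and $\theta=\frac7{64}$. A direct spectral estimate bounds the normalized off-diagonal terms by $q^\theta Z^{1/2}$, which is not enough. Blomer--Mili\'cevi\'c \cite{BM} remove the factor $q^\theta$ by H\"older's inequality. We use an operator form of their idea, based on
\[
\|AP\|^2=\langle P,A^*AP\rangle\le\|P\|\,\|A^*AP\|,
\]
where $P$ is a Poincar\'e series of frequency $q$ and $A$ is a sum of Hecke operators. The Weil bound controls the first factor, so only $q^{\theta/2}$ is lost. This works even when $q$ is divisible by high powers of primes in the level $D\ell^2$.

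\subsection{Final steps: Sali\'e sums}
There remains the range $Z\gtrsim q^{-\theta}$. The functional equation turns it into a bilinear form with Sali\'e sums, whose lengths have product about $q/Z$. When the lengths are comparable, an additive energy bound gives a saving up to product $q^{6/5}$, and there is room to spare since $\theta<\frac15$.

\section{Preliminaries}

\subsection{Notation}
We write $e(t)=\exp(2\pi it)$. The bound $X\ll q^{o(1)}Y$ means that $X\ll_\varepsilon q^\varepsilon Y$ for all $\varepsilon>0$. Implied constants may depend on $f,g,\kappa,D$, except in Section \ref{sec:shifted}, where they depend on the forms only through $\kappa$. We write $\chi_c=(\frac{\cdot}{c})$ for the Jacobi symbol, $\omega(c)$ for the number of prime factors of $c$, and $\tau(\xi,n)=\sum_{x\bmod c}\xi(x)e(nx/c)$ for the Gauss sum of a character $\xi$ modulo $c$. The letter $\ell$ denotes a square-free integer coprime to $D$.

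\subsection{Forms of half-integral weight}
A form $f\in S_\kappa(D,\psi)$ satisfies
\[
f(\gamma z)=\psi(d)\big((\tfrac cd)\epsilon_d^{-1}\big)^{2\kappa}(cz+d)^\kappa f(z),\qquad \gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(D),
\]
where $\epsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod4$. The map $f\mapsto\tilde f$ is an isometry onto $S_\kappa(D,\bar\psi(\frac D\cdot))$, and applying it twice returns $f$ \cite[Proposition 1.4]{Sh}.

The function $\Phi_f(z):=(\Im z)^{\kappa/2}f(z)$ is bounded, and
\begin{equation}\label{eq:alpha}
\Phi_f\Big(x+\frac iM\Big)=\sum_{m\ge1}\alpha_me(mx),\qquad \alpha_m:=\frac{a_f(m)}{\sqrt M}\Big(\frac mM\Big)^{\frac{\kappa-1}2}\exp\Big(-\frac{2\pi m}M\Big).
\end{equation}
So $\|\alpha\|\ll1$ by Parseval. We write $\beta_n$ for the coefficients attached in the same way to $g$ and $N$. We truncate these sequences at $q^{o(1)}M$ and $q^{o(1)}N$ without further comment, the error being negligible. The only pointwise bound we need is the classical one (see \cite[Chapter 5]{IwT}),
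\begin{equation}\label{eq:pointwise}
a_f(n)\ll n^{1/4+o(1)}.
\end{equation}

\begin{lemma}\label{lem:recip}
Let $c\ge1$, $(c,aD)=1$ and $b\equiv-\bar{Da}\pmod c$. For $w\in\H$, one has
\[
f\Big(\frac ac+w\Big)=\eta(c)\chi_c(a)\,(-ic\sqrt Dw)^{-\kappa}\,\tilde f\Big(\frac bc-\frac1{Dc^2w}\Big),
\]
where $|\eta(c)|=1$ and $\eta(c)$ depends only on $c,\kappa,D,\psi$. In particular,
\begin{equation}\label{eq:recip}
\Phi_f\Big(\frac ac+\frac iM\Big)=\eta(c)\chi_c(a)\,\Phi_{\tilde f}\Big(\frac bc+\frac{iM}{Dc^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may take $a,b>0$, and write $cv-Dab=1$. Put $z=\frac ac+w$ and $z'=\frac bc-\frac1{Dc^2w}$. The matrix $\left(\begin{smallmatrix}c&-b\\-Da&v\end{smallmatrix}\right)\in\Gamma_0(D)$ sends $z'$ to $-1/(Dz)$, and $v-Daz'=z/(cw)$. Now apply the transformation law of $\tilde f$ in the identity $f(z)=(-i\sqrt Dz)^{-\kappa}\tilde f(-1/(Dz))$. Since $cv\equiv1\pmod{Da}$ and $4\mid D$, we have $(\frac{-Da}v)=(\frac{-D}c)\chi_c(a)$. The other factors of the multiplier depend only on $v\equiv\bar c\pmod D$.
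\end{proof}

\begin{lemma}\label{lem:twist}
Let $\nu$ be a function on $\Z/\ell\Z$ with $\nu(u^2m)=\nu(m)$ for all units $u$. Then the series $f_\nu$ with coefficients $\nu(m)a_f(m)$ lies in $S_\kappa(D\ell^2,\psi)$.
\end{lemma}

\begin{proof}
We have $f_\nu(z)=\sum_{j\bmod\ell}\hat\nu(j)f(z+j/\ell)$, where $\hat\nu(u^2j)=\hat\nu(j)$. If $\gamma\in\Gamma_0(D\ell^2)$ has bottom row $(c,d)$, then $\left(\begin{smallmatrix}1&j/\ell\\0&1\end{smallmatrix}\right)\gamma\left(\begin{smallmatrix}1&-jd^2/\ell\\0&1\end{smallmatrix}\right)$ lies in $\Gamma_0(D)$ and has bottom row $(c,d-cjd^2/\ell)$. It has the same multiplier as $\gamma$, as in \cite[Lemma 3.6]{Sh}.
\end{proof}

\subsection{Hecke operators and Poincar\'e series}\label{subsec:hecke}
Let $\Gamma=\Gamma_0(D_1)$ act on $\PSL_2(\R)$, on $\H$, or diagonally on $\H\times\H$. For a $\Gamma$-invariant function $\Xi$, put
\[
T_m\Xi(\bz):=\frac1{\sqrt m}\sum_{ad=m}\sum_{b\bmod d}\Xi\Big(\frac{a\bz+b}d\Big)\quad\text{if }(m,D_1)=1,
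\]
\[
T_m\Xi(\bz):=\frac1{\sqrt m}\sum_{\gamma\in\Gamma_0(mD_1)\backslash\Gamma}\Xi(m\gamma\bz)\quad\text{if }m\mid D_1^\infty.
\]
In general, let $T_m:=T_{m_0}T_{m/m_0}$ with $m_0=(m,D_1^\infty)$. The operators of the first kind are self-adjoint, and satisfy $T_mT_n=\sum_{t\mid(m,n)}T_{mn/t^2}$.

\begin{lemma}\label{lem:KS}
Let $\theta=\frac7{64}$. On the orthogonal complement of the constants in $L^2(\Gamma\backslash\PSL_2(\R))$, the operator $T_m$ has norm $\ll(D_1m)^{o(1)}D_1m^\theta$.
\end{lemma}

\begin{proof}
For $(m,D_1)=1$, this follows from the Kim--Sarnak bound \cite[Appendix 2]{KS}, without the factor $D_1$. For $m\mid D_1^\infty$, the number $m^{-1/2}\langle T_m\Xi_1,\Xi_2\rangle$ is an adelic matrix coefficient between two $K_0(D_1)$-fixed vectors, taken at $\operatorname{diag}(m,1)^{\pm1}$ in the places dividing $m$. By the same bound and the standard estimate for matrix coefficients (see \cite[\S9.1]{Ve}), it is
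\[
\ll[\mathrm{SL}_2(\Z):\Gamma]\,m^{-1/2+\theta+o(1)}\|\Xi_1\|\|\Xi_2\|.\qedhere
\]
\end{proof}

Suppose that $B$ has compact support modulo $\Gamma_\infty$ and has \emph{frequency} $n\in\Z$, meaning that $B(\bz+t)=e(nt)B(\bz)$ for real $t$. Put $P[B](\bz):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}B(\gamma\bz)$ and $B^{(m)}(\bz):=B(m\bz)$.

\begin{lemma}\label{lem:heckeP}
If every prime factor of $(m,n)$ divides $D_1$, then $T_mP[B]=m^{-1/2}P[B^{(m)}]$.
\end{lemma}

\begin{proof}
If $(m,nD_1)=1$, the usual rearrangement of cosets lets us apply the sum over $a,d,b$ to $B$ before forming the Poincar\'e series. The sum over $b$ then vanishes unless $d=1$. If $m\mid D_1^\infty$, the map $(c,d)\mapsto(mc,d)$ on bottom rows shows that $P[B](m\bz)$ is the Poincar\'e series of $B^{(m)}$ for $\Gamma_0(mD_1)$, and we take the trace to $\Gamma$. The general case follows by composition.
\end{proof}

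Finally, for $z\in\H$ and $X>0$, we have by \cite[Lemma 2.10]{IwS} that
\begin{equation}\label{eq:mult}
\#\{\gamma\in\Gamma_\infty\backslash\Gamma:\Im\gamma z>1/X\}\ll1+X/D_1.
\end{equation}

\section{Sieving for primitive characters}\label{sec:sieve}

\subsection{The relevant projections}
Equip $(\Z/q\Z)^\times$ with its probability measure, and consider the functions
\[
e_m(x):=e\Big(\frac{mx}q\Big),\qquad F_M(x):=\Phi_f\Big(\frac xq+\frac iM\Big),\qquad G_N(x):=\Phi_g\Big(\frac xq+\frac iN\Big).
\]
For $j\in\{0,1\}$, let $\Pi^j$ be the orthogonal projection onto the span of the characters $\xi$ for which $\xi\chi_q^j$ is primitive. We define a correlation and its diagonal part by
\[
K^j_{f,g}(M,N):=\langle\Pi^jF_M,G_N\rangle,\qquad \Delta^j_{f,g}(M,N):=\sum_{n\ge1}\alpha_n\bar\beta_n\|\Pi^je_n\|^2.
\]

\begin{proposition}[From central values to correlations]\label{prop:integral}
One has
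\[
\mM(f,g;q)=\frac{(2\pi)^\kappa}{\Gamma(\kappa/2)^2}\frac{\phi(q)^2}q\iint_{MN\le Dq^2}\Big(K^0_{f,g}(M,N)+K^1_{\tilde f,\tilde g}(M,N)\Big)\frac{dM\,dN}{MN}.
\]
\end{proposition}

\begin{proof}
For primitive $\chi$, Hecke's integral gives
\[
L(\tfrac12,f,\chi)=\frac{(2\pi)^{\kappa/2}}{\Gamma(\kappa/2)}\frac{\phi(q)}{\tau(\bar\chi,1)}\int_0^\infty\langle F_M,\chi\rangle\frac{dM}M.
\]
This converges absolutely by \eqref{eq:recip}. Summing over $\chi$, we get the integral of $K^0_{f,g}$ over all $M,N>0$.

The unitary map $(J\Xi)(x):=\eta(q)\chi_q(x)\Xi(-\bar{Dx})$ sends a character $\xi$ to a multiple of $\bar\xi\chi_q$, so $\Pi^0J=J\Pi^1$. Hence \eqref{eq:recip} gives $K^0_{f,g}(M,N)=K^1_{\tilde f,\tilde g}(Dq^2/M,Dq^2/N)$. We use this in the region $MN>Dq^2$.
\end{proof}

\subsection{Coefficients at multiples of $\ell$}
Let $f_\ell$ denote the form $f_\nu$ with $\nu(m)=\one_{\ell\mid m}$. The next identity has the same source as the vanishing of the Hecke operators of non-square index in \cite{Sh}.

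\begin{lemma}\label{lem:mean}
One has $\langle f_\ell,g_\ell\rangle=\langle f,g\rangle/\ell$.
\end{lemma}

\begin{proof}
Mean values may be computed on any small enough congruence subgroup, and are unchanged by substitutions from $\mathrm{GL}_2^+(\mathbb Q)$. Since $f_\ell$ is the average of the translates of $f$ by multiples of $1/\ell$,
\[
\langle f_\ell,g_\ell\rangle=\frac1\ell\sum_{c\mid\ell}\ \sum_{a\in(\Z/c\Z)^\times}\Big\langle f\Big(\cdot+\frac ac\Big),g\Big\rangle.
\]
Put $w'=-1/(Dw)$. By Lemma \ref{lem:recip},
\[
(\Im w)^\kappa f\Big(w+\frac ac\Big)\bar{g(w)}=\eta(c)\chi_c(a)\,c^{-\kappa}(\Im w')^\kappa\tilde f\Big(\frac{w'+bc}{c^2}\Big)\bar{\tilde g(w')}.
\]
As $\tilde g$ has period $1$, the substitution $w'\mapsto w'-bc$ removes $b$. So the mean value is $\chi_c(a)$ times a number independent of $a$. For square-free $c>1$, the sum over $a$ therefore vanishes.
\end{proof}

\begin{lemma}\label{lem:multiples}
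For $X\ge1$, one has $\sum_{m\le X,\ \ell\mid m}|a_f(m)|^2\ll X^{1+o(1)}\ell^{-1/3}$.
\end{lemma}

\begin{proof}
We may assume $\ell\le X$. By Parseval, the sum is $\ll\int_{1/X}^\infty\int_0^1|\Phi_{f_\ell}|^2\,y^{-2}dx\,dy$. Fold this integral onto $\Gamma_0(D\ell^2)\backslash\H$. By \eqref{eq:mult} and Lemma \ref{lem:mean}, it is $\ll\ell^{o(1)}(\ell+X/\ell)$. This suffices if $\ell\le X^{3/4}$. For larger $\ell$, use the bound $X^{3/2+o(1)}/\ell$ from \eqref{eq:pointwise}.
\end{proof}

\subsection{Passing to shifted convolution sums}

\begin{proposition}\label{prop:sieve}
Let $j\in\{0,1\}$ and $q^{-1}\le M,N\le q^3$. Then
\[
K^j_{f,g}(M,N)-\Delta^j_{f,g}(M,N)=\sum_{\ell\mid q}\mu(\ell)\mO_\ell,
\]
where each $\mO_\ell$ satisfies both of the bounds
\begin{align}
\mO_\ell&\ll q^{o(1)}\ell^{-1/6},\label{eq:tail}\\
\mO_\ell&\ll q^{o(1)}\max_{d\mid q}\frac{\ell d}q\Bigg|\sum_{\substack{m\equiv n\ (\mathrm{mod}\ d)\\ m\ne n}}\nu(m)\alpha_m\bar{\nu(n)\beta_n}\Bigg|.\label{eq:toshift}
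\end{align}
Here $\nu$ is as in Lemma \ref{lem:twist}, with $|\nu|\le1$, and $\Phi_{f_\nu},\Phi_{g_\nu}\ll1$ uniformly in $\ell$.
\end{proposition}

\begin{proof}
Let $E^j_\ell$ project onto the characters $\xi$ for which the conductor of $\xi\chi_q^j$ divides $q/\ell$. Then $\Pi^j=\sum_{\ell\mid q}\mu(\ell)E^j_\ell$ and $E^j_\ell=\prod_{p\mid\ell}E^j_p$. If $p^2\mid q$, then $E^j_p$ averages over translations by multiples of $q/p$, so $E^j_pe_m=\one_{p\mid m}e_m$. If $p\,\|\,q$, it projects onto $\chi_p^j$ in the component modulo $p$.

Write $\ell=\ell_1\ell_2$, where $\ell_1$ collects the primes with $p\,\|\,q$, and put $q'=q/\ell_1$. Define
\[
\nu(m):=\one_{\ell_2\mid m}\,\frac{\tau(\chi_{\ell_1}^j,m)}{\phi(\ell_1)},
\]
where $\chi_{\ell_1}^0$ is the principal character modulo $\ell_1$. The form $f_\nu$ is an average of signed translates of $f$, so $\Phi_{f_\nu}\ll1$. By the Chinese remainder theorem,
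\begin{equation}\label{eq:El}
\langle E^j_\ell F_M,G_N\rangle=\frac1{\phi(q')}\sum_{x\in(\Z/q'\Z)^\times}\sum_{m,n}\nu(m)\alpha_m\bar{\nu(n)\beta_n}\,e\Big(\frac{(m-n)x}{q'}\Big).
\end{equation}
Let $\mO_\ell$ be the contribution of $m\ne n$. The decomposition follows, and opening the Ramanujan sum gives \eqref{eq:toshift}.

For \eqref{eq:tail}, we first claim that
\begin{equation}\label{eq:two}
\|E^1_\ell F_M\|^2\ll q^{o(1)}\Big(\frac1{\ell_1}+\frac Mq\Big)\ell_2^{-1/3},\qquad \|E^0_\ell F_M\|^2\ll q^{o(1)}\Big(1+\frac Mq\Big)\ell^{-1/3}.
\end{equation}
Take $G_N=F_M$ in \eqref{eq:El}, and extend the sum to all $x$ modulo $q'$ by positivity. If $j=1$, then $|\nu(m)|^2\ll q^{o(1)}\ell_1^{-1}\one_{\ell_2\mid m}$, and each class modulo $q'$ contains $\ll q^{o(1)}(1+M/q')$ relevant values of $m$. Lemma \ref{lem:multiples} gives the first bound. If $j=0$, then
\[
\nu(m)=\frac1{\phi(\ell_1)}\sum_{t\mid\ell_1}t\,\mu(\ell_1/t)\one_{t\ell_2\mid m}.
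\]
As $(t,q')=1$, the term indexed by $t$ has squared norm
\[
\ll q^{o(1)}\Big(\frac t{\ell_1}\Big)^2\Big(1+\frac M{tq'}\Big)(t\ell_2)^{-1/3}\ll q^{o(1)}\Big(1+\frac Mq\Big)\ell^{-1/3}.
\]
This proves \eqref{eq:two}. The same computations give $\sum_m|\nu(m)\alpha_m|^2\ll q^{o(1)}\ell^{-1/3}$, so the diagonal of \eqref{eq:El} is $\ll q^{o(1)}\ell^{-1/3}$.

Next, $E^j_\ell J=JE^{1-j}_\ell$, with $J$ as in the proof of Proposition \ref{prop:integral}. So $\|E^j_\ell F_M\|$ is unchanged when $(j,f,M)$ is replaced by $(1-j,\tilde f,Dq^2/M)$, and both bounds in \eqref{eq:two} are available. With $U=M/q$ if $j=0$ and $U=q/M$ if $j=1$, we obtain
\[
\|E^j_\ell F_M\|^2\ll q^{o(1)}\ell_2^{-1/3}\min\Big(\frac{1+U}{\ell_1^{1/3}},\ \frac1{\ell_1}+\frac1U\Big)\ll q^{o(1)}\ell^{-1/6}.
\]
The same holds for $G_N$, and \eqref{eq:tail} follows by Cauchy--Schwarz.
\end{proof}

\section{The shifted convolution argument}\label{sec:shifted}

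Detecting shifted convolution sums with Poincar\'e series goes back to Selberg, and the use of translated vectors for this purpose appears in \cite{BH}. We work on $\H\times\H$, where only the norms of these series are needed.

\begin{proposition}\label{prop:shifted}
Let $f,g\in S_\kappa(D_1,\psi)$ with $|\Phi_f|,|\Phi_g|\le1$. Let $d\ge1$ and $M\le N$, with $D_1,d,N,M^{-1}\le q^{O(1)}$. Put
\[
\mS:=\sum_{\substack{m\equiv n\ (\mathrm{mod}\ d)\\ m\ne n}}\alpha_m\bar\beta_n,\qquad W:=\frac N{dM}.
\]
Then
\[
|\mS|^2\ll q^{o(1)}D_1^2\Big(1+\frac{MN}{d^2}\Big)^{1/2}\times\begin{cases}d^\theta\,(W+W^{1/2}d^{-1/4})&\text{for all }d,\\ W+W^{1/2}&\text{if }(d,D_1)=1.\end{cases}
\]
\end{proposition}

\subsection{Norms of Poincar\'e series}
Let $\Gamma=\Gamma_0(D_1)$ act diagonally on $\Omega=\H\times\H$, with the product of the hyperbolic measures. Write $\bz=(z,z')=(x+iy,x'+iy')$.

Away from the diagonal, $\Omega$ is the product of $\PSL_2(\R)$ with a half-line, which records the distance from $z$ to $z'$. Thus Lemma \ref{lem:KS} applies to functions in $L^2(\Gamma\backslash\Omega)$ that are orthogonal to all functions of the distance. By unfolding, every Poincar\'e series of nonzero frequency has this property.

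We say that $B$ has \emph{type} $(n;M,N)$ if
\[
B(\bz)=e(nx')\,w\big(Ny',My,M(x-x')\big),
\]
where the \emph{profile} $w$ is smooth and supported in a fixed compact subset of $(0,\infty)^2\times\R$, and $w$ and its first derivatives are $O(1)$. The support of $B$ has measure $\ll N$ in $\Gamma_\infty\backslash\Omega$.

\begin{lemma}\label{lem:poincare}
Let $B$ have type $(\pm1;M_0,N_0)$, where $M_0\le N_0$ and $q^{-o(1)}\le N_0\le q^{O(1)}$. Put $\mP_n:=(nN_0)^{-1/2}P[B^{(n)}]$. For complex numbers $b_r$ and $1\le n\le q^{O(1)}$, one has
\begin{align}
\Big\|\sum_{r\le R}b_r\mP_r\Big\|^2&\ll(1+RM_0)\sum_{r\le R}|b_r|^2,\label{eq:Pa}\\
\|\mP_n\|^2&\ll q^{o(1)}(1+\sqrt n\,M_0).\label{eq:Pb}
\end{align}
\end{lemma}

\begin{proof}
The functions $(rN_0)^{-1/2}B^{(r)}$ are orthogonal in $L^2(\Gamma_\infty\backslash\Omega)$ and have bounded norms. For $r\le R$ they are supported on $y\gg1/(RM_0)$. So \eqref{eq:Pa} follows from \eqref{eq:mult}, Cauchy--Schwarz and unfolding.

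For \eqref{eq:Pb}, the double coset decomposition gives
\[
\|\mP_n\|^2=O(1)+\frac1{nN_0}\sum_{\substack{c\ge1\\ D_1\mid c}}S(n,n;c)I_c,\qquad I_c:=\int_\Omega B^{(n)}\Big(\frac{-1}{c^2\bz}\Big)\bar{B^{(n)}(\bz)}\,d\bz,
\]
where $S(n,n;c)$ is the Kloosterman sum. On the support of the integrand we have $|cz|\asymp|cz'|\asymp1$ and $y\asymp1/(nM_0)$. Hence $I_c=0$ unless $c\ll nM_0$.

Fix $y$, $y'$ and $x-x'$; these range over a set of measure $\ll nN_0$. Put $u=cx'\ll1$ and $v=cy'\asymp c/(nN_0)$. The integral over $x'$ is
\[
\frac1c\int A(u)\,e\Big(\mp\frac nc\Big(u+\Re\frac1{u+iv}\Big)\Big)du.
\]
Up to a bounded factor, $A(u)$ is $w$ evaluated at three rational functions of $u$ of bounded degree. These are monotone on $O(1)$ intervals, so $A$ has total variation $O(1)$.

If $v$ is below a small constant, then $|u|\asymp1$ on the support, and the phase has second derivative of size $n/c$. The integral over $u$ is then $\ll(c/n)^{1/2}$. Otherwise $c/n\gg N_0$, and this bound holds trivially up to $q^{o(1)}$. Therefore $I_c\ll q^{o(1)}nN_0(cn)^{-1/2}$. The Weil bound now gives
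\[
\|\mP_n\|^2\ll1+q^{o(1)}n^{-1/2}\sum_{c\ll nM_0}(n,c)^{1/2}\ll q^{o(1)}(1+\sqrt n\,M_0).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:holder}
In Lemma \ref{lem:poincare}, suppose that $M_0=M/(Hd)$ with $1\le H\le q^{O(1)}$. For $c_h\ll1$, one has
\[
\Big\|\sum_{h\le2H}c_h\mP_{hd}\Big\|^2\ll q^{o(1)}D_1H\Big(1+\frac{HM}d\Big)^{1/2}\times\begin{cases}d^\theta\big(1+\frac M{H\sqrt d}\big)^{1/2}&\text{for all }d,\\[2pt] \big(1+\frac MH\big)^{1/2}&\text{if }(d,D_1)=1.\end{cases}
\]
\end{lemma}

\begin{proof}
Write $h=h_0h'$ with $h_0\mid(dD_1)^\infty$ and $(h',dD_1)=1$. There are $q^{o(1)}$ values of $h_0\le2H$, so we may fix one. Put $H'=2H/h_0$ and $A=\sum_{h'}c_{h_0h'}T_{h'}$. The Hecke relations give
\[
A^*A=\sum_{\substack{r\le H'^2\\(r,dD_1)=1}}b_rT_r,\qquad b_r\ll q^{o(1)}\frac{H'}{\sqrt r}.
\]
Choose a factorization $h_0d=n_0n_1$ with $(n_1,n_0D_1)=1$. By Lemma \ref{lem:heckeP}, our sum is $AT_{n_1}\mP_{n_0}$, and
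\[
\|AT_{n_1}\mP_{n_0}\|^2=\langle T_{n_1}^2\mP_{n_0},A^*A\mP_{n_0}\rangle=\Big\langle\sum_{t\mid n_1}\mP_{n_0t^2},\ T_{n_0}\sum_rb_r\mP_r\Big\rangle.
\]
By Lemmas \ref{lem:KS} and \ref{lem:poincare}, this is
\[
\ll q^{o(1)}\big(1+\sqrt{n_0}\,n_1M_0\big)^{1/2}\,D_1n_0^\theta\,\frac H{h_0}\,(1+H^2M_0)^{1/2}.
\]
For the first bound, take $n_1=1$. For the second, take $n_0=(h_0,D_1^\infty)$. In both cases the factor $1/h_0$ absorbs the other powers of $h_0$, since $\theta<\frac12$.
\end{proof}

\subsection{Unfolding}

\begin{proof}[Proof of Proposition \ref{prop:shifted}]
Let $\Theta(x)=\Phi_f(x+\frac iM)\bar{\Phi_g(x+\frac iN)}$, with Fourier coefficients $\hat\Theta(n)$. Then $\mS=\sum_{h\ne0}\hat\Theta(hd)$. It suffices to treat the terms with $H\le\pm h<2H$, where $1\le H\le q^{o(1)}N/d$.

Since $f$ and $g$ have the same multiplier, the function
\[
\Psi(\bz):=\Phi_f(z)\bar{\Phi_g(z')}\Big(\frac{z-\bar{z'}}{i\,|z-\bar{z'}|}\Big)^\kappa
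\]
is $\Gamma$-invariant, and $|\Psi|\le1$. By the mean value property, $f(x+\frac iM)$ is the average of $f(x+\frac{i+\zeta}M)$ against a smooth radial weight on $|\zeta|\le\frac12$. Do the same for $g$, with a variable $\zeta'$, and keep $s=\Re\zeta'$ as a parameter. After a change of variables and folding, we find that
\[
\hat\Theta(n)=\frac1N\int_{|s|\le1/2}e\Big(\frac{ns}N\Big)\big\langle\Psi,P[B_{n,s}]\big\rangle\,ds.
\]
Here $B_{n,s}$ has type $(n;M,N)$, and its profile $w$ does not depend on $n$. Each derivative of $w$ is bounded uniformly, because $M\le N$.

We now separate $h$ from the profile. Write $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ for the argument of $w$. Mellin inversion along rays gives $w(\lambda)=\int_\R\lambda_1^{it}\,v_t(\lambda_2/\lambda_1,\lambda_3/\lambda_1)\,dt$, where $v_t$ and its derivatives decay rapidly in $t$. Choose $V\in C_c^\infty(0,\infty)$ equal to $1$ on a large fixed interval. Then for $H\le h<2H$,
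\[
w(\lambda)=\int_\R\Big(\frac hH\Big)^{-it}w_t\Big(\frac hH\lambda\Big)dt,\qquad w_t(\lambda):=V(\lambda_1)\lambda_1^{it}\,v_t\Big(\frac{\lambda_2}{\lambda_1},\frac{\lambda_3}{\lambda_1}\Big).
\]
The function of type $(\pm hd;M,N)$ with profile $w_t(h\lambda/H)$ equals $B^{(hd)}$, where $B$ has profile $w_t$ and type $(\pm1;\frac M{Hd},\frac N{Hd})$. In particular, $B$ does not depend on $h$.

All these Poincar\'e series are supported on pairs at distance at most $\log(N/M)+O(1)$. Such pairs form a set of measure $\ll D_1^{1+o(1)}N/M$ in $\Gamma\backslash\Omega$. By Cauchy--Schwarz,
\[
\Big|\sum_{H\le h<2H}\hat\Theta(\pm hd)\Big|^2\ll q^{o(1)}\frac{D_1}M\sup\Big\|\sum_{h\le2H}c_h\mP_{hd}\Big\|^2,
\]
the supremum being over $B$ of the above type and $c_h\ll1$. Now apply Lemma \ref{lem:holder}. The resulting bounds increase with $H$, so we may put $H=q^{o(1)}N/d$.
\end{proof}

\section{Bilinear forms with Sali\'e sums}\label{sec:salie}

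For odd $c$ and $(mn,c)=1$, Sali\'e's formula \cite[Lemma 12.4]{IK} states that
\begin{equation}\label{eq:salie}
\Sal(m,n;c):=\sum_{x\in(\Z/c\Z)^\times}\chi_c(x)\,e\Big(\frac{mx+n\bar x}c\Big)=\epsilon_c\chi_c(m)\sqrt c\sum_{y^2\equiv mn\ (\mathrm{mod}\ c)}e\Big(\frac{2y}c\Big).
\end{equation}
Bilinear forms in these sums can be bounded through the additive energy of square roots. For prime moduli this method is due to \cite{DKSZ,KSSZ}, and the quadratic congruence below already appears in \cite{DZ}. See \cite{Ba} for extensions. We give short proofs of the versions that we need, for all odd moduli.

\subsection{Odd moduli}
For a unit $k$ modulo $c$, put
\[
\mathcal U(N,k):=\{(m,u):1\le m\le N,\ u\in(\Z/c\Z)^\times,\ ku^2\equiv m\ (\mathrm{mod}\ c)\}.
\]
This set has at most $2^{\omega(c)}N$ elements. Let $r(t)$ count the pairs $(m,u),(m',u')$ in it with $u-u'\equiv t\pmod c$.

\begin{lemma}\label{lem:energy}
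For odd $c$ and $N\ge1$, one has $\sum_{t\bmod c}r(t)^2\ll c^{o(1)}(N^4/c+N^{5/2})$.
\end{lemma}

\begin{proof}
If $N>c$, then $r(t)\ll N^2/c$ and we are done. Let $N\le c$, and put $c_0=(t,c)$ and $c_1=c/c_0$. Every pair counted by $r(t)$ satisfies
\[
m-m'\equiv kt(u+u'),\qquad 2(m+m')\equiv k\big((u+u')^2+t^2\big)\pmod c.
\]
In particular, $c_0\mid m-m'$. If $c_0>N$, then $m=m'$. The sum of $r(t)$ over such $t$ is $\ll c^{o(1)}N$, so they contribute $\ll c^{o(1)}N^2$. It remains to show that $r(t)\ll c^{o(1)}(N^2/c+N^{1/2})$ when $c_0\le N$.

Put $x=(m-m')/c_0$, so that $|x|\le X:=N/c_0$. The two congruences give $m+m'\equiv Ax^2+A'\pmod{c_1}$, where $A,A'$ depend only on $t$ and $k$, and $(A,c_1)=1$. The pair $(x,m+m')$ determines $m$ and $m'$. Detect the range of $m+m'$ with a majorant whose Fourier transform has compact support. With $H=c_1/N$, we get
\[
r(t)\ll\frac{c^{o(1)}}H\sum_{|h|\le H}|S_h|,\qquad S_h:=\sum_{|x|\le X}e\Big(\frac{hAx^2}{c_1}\Big).
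\]
The term $h=0$ gives $c^{o(1)}N^2/c$. If $H\ge1$, then $X\le HX\le c_1$, and Weyl differencing gives
\[
\sum_{1\le h\le H}|S_h|^2\ll HX+c^{o(1)}\sum_{1\le n\le4HX}\min\Big(X,\Big\|\frac{An}{c_1}\Big\|^{-1}\Big)\ll c^{o(1)}c_1.
\]
So the terms $h\ne0$ contribute $\ll c^{o(1)}(c_1/H)^{1/2}=c^{o(1)}N^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:bilinear}
Let $c$ be odd, $(a,c)=1$ and $M,N\ge1$. Consider the matrix with entries $\sum_{y^2\equiv amn\ (\mathrm{mod}\ c)}e(2y/c)$, indexed by $m\le M$ and $n\le N$ coprime to $c$. Its operator norm is at most $c^{o(1)}$ times each of
\[
c^{\frac18}\big(M^{\frac5{16}}+M^{\frac12}c^{-\frac18}\big)\big(N^{\frac5{16}}+N^{\frac12}c^{-\frac18}\big)\qquad\text{and}\qquad N^{\frac12}+M^{\frac12}c^{\frac14}+(MN/c)^{\frac12}.
\]
\end{proposition}

\begin{proof}
Split $m$ into the $2^{\omega(c)}$ classes modulo squares. If $m\equiv ku^2$, the entry vanishes unless $n\equiv\bar{ak}v^2$ for some $v$. In that case it equals $2^{-\omega(c)}\sum_{u,v}e(2uv/c)$. So it suffices to bound the matrix $\mathcal F=(e(2uv/c))$ indexed by $\mathcal U(M,k)\times\mathcal U(N,\bar{ak})$.

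Let $r_1,r_2$ be the counting functions of these two sets. Then
\[
\|\mathcal F\|^4\le\operatorname{Tr}\big((\mathcal F\mathcal F^*)^2\big)=\sum_{s,t\bmod c}r_1(s)r_2(t)\,e\Big(\frac{2st}c\Big)\le\sqrt c\,\|r_1\|\|r_2\|.
\]
Lemma \ref{lem:energy} gives the first bound.

For the second, majorize the range of $n$ as in Lemma \ref{lem:energy}, and extend the sum to all $v$ modulo $c$. This dominates $\mathcal F\mathcal F^*$ by a Hermitian matrix with entries
\[
\ll\frac Nc\sum_{|h|\le c/N}\Big|\sum_{v\bmod c}e\Big(\frac{h\bar{ak}v^2+2(u-u')v}c\Big)\Big|\ll N\one_{u=u'}+c^{1/2+o(1)},
\]
since each Gauss sum is at most $\sqrt{c\,(h,c)}$. Its row sums are $\ll c^{o(1)}(N(1+M/c)+M\sqrt c)$.
\end{proof}

\subsection{Returning to the correlations}

\begin{corollary}\label{cor:bilinear}
Let $j\in\{0,1\}$, $q^{-o(1)}\le M\le N$ and $MN\le Dq^2$. With $Y:=Dq^2/N$, one has
\begin{align}
K^j_{f,g}(M,N)&\ll q^{-\frac38+o(1)}\big(M^{\frac5{16}}+M^{\frac12}q^{-\frac18}\big)\big(Y^{\frac5{16}}+Y^{\frac12}q^{-\frac18}\big),\label{eq:B1}\\
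K^j_{f,g}(M,N)&\ll q^{o(1)}\big((Y/q)^{\frac12}+M^{\frac12}q^{-\frac14}\big).\label{eq:B2}
\end{align}
\end{corollary}

\begin{proof}
Apply \eqref{eq:recip} to $G_N$. This writes $K^j_{f,g}(M,N)$ as a bilinear form in $m\le q^{o(1)}M$ and $n\le q^{o(1)}Y$, with coefficients of bounded $\ell^2$ norm and kernel
\[
\frac1{\phi(q)}\sum_{x\in(\Z/q\Z)^\times}(\Pi^je_m)(x)\,\chi_q(x)\,e\Big(\frac{n\bar{Dx}}q\Big).
\]
The kernel factors over $p^k\,\|\,q$. In each factor $m$ and $n$ are multiplied by fixed units, which we suppress.

If $k\ge2$, the local projection fixes $e_m$ when $p\nmid m$ and kills it otherwise. The same holds for the function of $n$. So the local factor is $\one_{p\nmid mn}\Sal(m,n;p^k)/\phi(p^k)$. If $k=1$, it is
\[
\frac{\Sal(m,n;p)}{p-1}-\frac{\tau(\chi_p^j,m)\,\tau(\chi_p^{1-j},n)}{(p-1)^2}.
\]
We split this into three terms. The first is $\one_{p\nmid mn}\Sal(m,n;p)/(p-1)$. The second is the rest of the expression on $p\nmid mn$, and has size $O(p^{-3/2})$. The third is supported on $p\mid mn$; it equals $\one_{p\mid n}\tau(\chi_p,m)/(p-1)$ if $j=0$, and $\one_{p\mid m}\tau(\chi_p,n)/(p-1)$ if $j=1$. The second and third terms are each a function of $m$ times a function of $n$.

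Multiplying out gives $q^{o(1)}$ terms, indexed by factorizations $q=ct_1t_2$ into coprime parts. Here $t_1$ and $t_2$ collect the primes where the second and third terms are chosen. By \eqref{eq:salie}, each term is $q^{-1/2+o(1)}t_1^{-1}$ times a bilinear form as in Proposition \ref{prop:bilinear}, with modulus $c$ and with one of the two lengths divided by $t_2$.

Expand the bounds of that proposition. A negative power of $c$ occurs only together with the square root of the product of the lengths. There the gain $t_1^{-1}t_2^{-1/2}$ allows us to replace $c$ by $q$. The other terms increase with $c$ and with the lengths. As $M\ll q$, this gives \eqref{eq:B1} and \eqref{eq:B2}.
\end{proof}

\section{The twisted second moment}\label{sec:moment}

\subsection{The off-diagonal terms}

\begin{proposition}\label{prop:off}
Let $\delta$ be as in Theorem \ref{thm:main}. For $j\in\{0,1\}$, $M,N\ge(\log q)^{-2}$ and $MN\le Dq^2$, one has
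\[
K^j_{f,g}(M,N)-\Delta^j_{f,g}(M,N)\ll q^{-\delta+o(1)}.
\]
\end{proposition}

\begin{proof}
By symmetry, assume $M\le N$. Put $Z=N/(qM)$ and $Y=Dq^2/N$, so that $M\le Y$ and $MY=Dq/Z$. Call $q$ \emph{rough} if all its prime factors are at least $q^{1/6}$, and set
\[
(\delta,\sigma):=\big(\tfrac1{36},\tfrac19\big)\ \text{ if $q$ is rough},\qquad(\delta,\sigma):=\big(\tfrac1{522},\tfrac7{64}+\tfrac{38}{522}\big)\ \text{ otherwise}.
\]
Both pairs satisfy
\begin{equation}\label{eq:numerics}
5\sigma\le1-16\delta,\qquad \sigma\le\tfrac3{16}-\tfrac{11}4\delta,\qquad \sigma+5\delta\le\tfrac14.
\end{equation}
If $q$ is rough, then \eqref{eq:tail} disposes of all $\ell>1$ in Proposition \ref{prop:sieve}.

\textbf{Case 1:} $Z\le q^{-\sigma}$. Insert Proposition \ref{prop:shifted} into \eqref{eq:toshift}, for the forms $f_\nu,g_\nu$ of level $D_1=D\ell^2$. We have $W=Zq/d$ and $1+MN/d^2\ll(q/d)^2$, so
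\[
\mO_\ell\ll\ell^3q^{\theta/2+o(1)}\big(Z^{1/2}+Z^{1/4}q^{-1/8}\big)\ll\ell^3q^{(\theta-\sigma)/2+o(1)}.
\]
If $q$ is not rough, this is $\ell^3q^{-19\delta+o(1)}$. We use it for $\ell\le q^{6\delta}$, and \eqref{eq:tail} for larger $\ell$. If $q$ is rough, the second bound of Proposition \ref{prop:shifted} gives $\mO_1\ll q^{o(1)}Z^{1/4}\le q^{-\delta+o(1)}$.

\textbf{Case 2:} $Z>q^{-\sigma}$ and $Y\le q^{1-2\delta}$. Here $MY\ll q^{1+\sigma}$, so $M\ll q^{2/3}$. By \eqref{eq:alpha}, the diagonal is $\ll q^{o(1)}(M/N)^{1/2}\le q^{(\sigma-1)/2+o(1)}$, which is acceptable. If $M\le q^{1/2-2\delta}$, then \eqref{eq:B2} suffices. Otherwise, \eqref{eq:B1} gives
\[
K^j_{f,g}(M,N)\ll q^{o(1)}\Big(q^{-\frac38}(MY)^{\frac5{16}}+\Big(\frac{MY}q\Big)^{\frac12}M^{-\frac3{16}}\Big)\ll q^{o(1)}\Big(q^{\frac{5\sigma-1}{16}}+q^{\frac\sigma2-\frac3{32}+\frac{3\delta}8}\Big).
\]
This is $\ll q^{-\delta+o(1)}$ by \eqref{eq:numerics}.

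\textbf{Case 3:} $Z>q^{-\sigma}$ and $Y>q^{1-2\delta}$. Now $N\ll q^{1+2\delta}$ and $M\ll q^{\sigma+2\delta}$. We estimate \eqref{eq:toshift} trivially. For each $m$ there are $\ll q^{o(1)}N/d$ values of $n\ne m$, and $\beta_n\ll q^{o(1)}N^{-1/4}$ by \eqref{eq:pointwise}. Hence
\[
\mO_\ell\ll\ell\,q^{-1+o(1)}M^{1/2}N^{3/4}\ll\ell\,q^{(\sigma+5\delta)/2-1/4+o(1)}\le\ell\,q^{-1/8+o(1)}.
\]
For rough $q$ we need only $\ell=1$. In general, combining this with \eqref{eq:tail} gives $\mO_\ell\ll q^{-1/56+o(1)}$.
\end{proof}

\subsection{The diagonal terms}
Define
\[
R_\ell(y):=\int_0^1\Phi_{f_\ell}(x+iy)\bar{\Phi_{g_\ell}(x+iy)}\,dx=\sum_{\ell\mid n}\frac{a_f(n)\bar{a_g(n)}}n(ny)^\kappa\exp(-4\pi ny).
\]
For $y\ge1$, one has $R_\ell(y)\ll\exp(-\ell y)$.

\begin{lemma}\label{lem:RS}
If $m\ge1$ is a power of $2$, then
\[
\int_{1/m}^{2/m}\Big|R_\ell(y)-\frac{\langle f,g\rangle}\ell\Big|\frac{dy}y\ll\ell^{-1/20}m^{-1/32}.
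\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:multiples}, the integral is $\ll m^{o(1)}\ell^{-1/3}$.

For a second bound, put $\Xi=\Phi_{f_\ell}\bar{\Phi_{g_\ell}}-\langle f,g\rangle/\ell$. This is a bounded function on $\Gamma_0(D\ell^2)\backslash\H$, and it has mean zero by Lemma \ref{lem:mean}. Let $B(z)=w(\Im z)$, where $|w|\le\one_{[1,2]}$. Then $\|P[B]\|\ll1$ by \eqref{eq:mult}. Since $2\mid D$, Lemmas \ref{lem:heckeP} and \ref{lem:KS} give
\[
\int_1^2\Big(R_\ell\Big(\frac ym\Big)-\frac{\langle f,g\rangle}\ell\Big)\bar{w(y)}\,\frac{dy}{y^2}=\frac{\langle\Xi,T_mP[B]\rangle}{\sqrt m}\ll(\ell m)^{o(1)}\ell^3m^{-25/64}.
\]
Choosing the argument of $w$ suitably, we get the same bound for the integral in the lemma. Now take the geometric mean of the two bounds, with weights $\frac{11}{12}$ and $\frac1{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Example \ref{ex:prime}]
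We replace each $K^j$ by $\Delta^j$ in Proposition \ref{prop:integral}. Both are negligible in the region $\min(M,N)<(\log q)^{-2}$, by exponential decay. The remaining region has measure $q^{o(1)}$. So by Proposition \ref{prop:off}, applied to $(f,g)$ and to $(\tilde f,\tilde g)$, the replacement costs $O(q^{1-\delta+o(1)})$.

A local computation with Gauss sums gives
\[
\frac{\phi(q)^2}q\|\Pi^je_n\|^2=\frac1q\sum_{\xi\chi_q^j\text{ primitive}}|\tau(\xi,n)|^2=\phi^*(q)\lambda^j_q(n).
\]
Indeed, only the case $j=1$, $p\,\|\,q$ involves an imprimitive $\xi$, and there the local factor is $((p-1)^2-p\one_{p\nmid n})/p$. Detecting the condition $MN\le Dq^2$ by Mellin inversion, we find that the diagonal terms contribute
\begin{equation}\label{eq:contour}
\frac{\phi^*(q)}{2\pi i}\int_{(1)}\mZ_q(1+2s)\frac{\Gamma(\frac\kappa2+s)^2}{\Gamma(\frac\kappa2)^2}\Big(\frac{Dq^2}{4\pi^2}\Big)^s\frac{ds}s.
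\end{equation}

Each $\lambda^j_q$ is uniformly bounded. It can be written as $\sum_{\ell\mid q}k_j(\ell)\one_{\ell\mid n}$, where $|k_j(\ell)|\le1$ and $\sum_{\ell\mid q}k_j(\ell)/\ell=\phi(q)/q$. Let $\tilde R_\ell$ be the analogue of $R_\ell$ for $\tilde f,\tilde g$, and put
\[
R:=\sum_{\ell\mid q}\big(k_0(\ell)R_\ell+k_1(\ell)\tilde R_\ell\big),\qquad \rho:=2\langle f,g\rangle\frac{\phi(q)}q.
\]
Then
\begin{equation}\label{eq:Zq}
\mZ_q(1+2s)=\frac{(4\pi)^{\kappa+2s}}{\Gamma(\kappa+2s)}\Big(\frac\rho{2s}+\int_0^\infty\big(R(y)-\rho\one_{y\le1}\big)y^{2s}\frac{dy}y\Big).
\end{equation}
By Lemma \ref{lem:RS}, the integral is holomorphic for $\Re s>-\frac1{64}$, and is $\ll q^{o(1)}$ for $-\frac1{72}\le\Re s\le1$. In this strip, $\Gamma(\frac\kappa2+s)^2/\Gamma(\kappa+2s)\ll(1+|s|)^{-1/2}$. We may therefore move the contour in \eqref{eq:contour} to $\Re s=-\frac1{72}$, where it contributes $O(q^{1-1/36+o(1)})$. The residue at $s=0$ is the main term of the theorem.

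It remains to estimate $z_q$. Since $\lambda_q^j\ll1$, we have $R(y)\ll1$. So \eqref{eq:Zq} and Lemma \ref{lem:RS} give
\[
z_q\ll1+\sum_{k\ge0}\min\Big(1,\,2^{-k/32}\prod_{p\mid q}\big(1+p^{-1/20}\big)\Big)\ll1+\sum_{p\mid q}p^{-1/20}\ll(\log q)^{19/20}.
\]
If $q=p$ is prime, then $k_j(1)=1+O(1/p)$, and the terms with $\ell=p$ contribute $O(p^{-1/20})$. Hence $z_p=z_1+O(p^{-1/20})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:det}]
Take a basis $(f_k)$ of $S_\kappa(D,\psi)$ that is orthonormal for $C(\cdot,\cdot)$. For odd $q$ we have $\phi^*(q)=q^{1-o(1)}$ and $\phi(q)/q\gg1/\log\log q$. By Theorem \ref{thm:main}, the matrix $(\mM(f_k,f_{k'};q))_{k,k'}$, divided by $2\phi^*(q)\phi(q)q^{-1}\log q$, tends to the identity. It is thus positive definite for large $q$. The hypothesis gives $\mM(f-g,f-g;q)=0$, so $f=g$.
\end{proof}

\end{document}
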